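\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label=(\alph*)}
\usepackage{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\hh}{\hat{h}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{LEM}{Lemma}[section]
\newtheorem{THM}[LEM]{Theorem}
\newtheorem{PROP}[LEM]{Proposition}
\newtheorem{COR}[LEM]{Corollary}
\newtheorem{THMA}{Theorem}
\renewcommand{\theTHMA}{\Alph{THMA}}
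\theoremstyle{definition}
\newtheorem{DEF}[LEM]{Definition}
\newtheorem{EXM}[LEM]{Example}

\begin{document}

\title{Sections with few zeros on algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H40; Secondary 11G10, 11G50, 14G40}

\begin{abstract}
Let $C$ be a smooth projective curve of genus $g$ over an algebraically closed field other than $\ol{\mathbb{F}}_p$. J.~Koll\'ar conjectured that for most ample line bundles $L$ on $C$, every section of every positive power of $L$ has at least $g$ distinct zeros. We prove this conjecture in characteristic zero, in particular over $\Qb$. If $C$ is defined over a number field and its Jacobian has geometric endomorphism ring $\bZ$, only finitely many line bundles of each degree over that field are exceptions. The proof rests on an approximation theorem for the images of a subvariety of an abelian variety under real homomorphisms.
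\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article is about the number of distinct zeros that a section of an ample line bundle on a curve must have. Let $C$ be a smooth projective curve of genus $g\geq 2$ over an algebraically closed field $K$. We call an ample line bundle $L$ on $C$ \emph{exceptional} if for some $m\geq 1$ there is a section of $L^{\otimes m}$ with fewer than $g$ distinct zeros.

If $K=\ol{\mathbb{F}}_p$, then every ample line bundle is exceptional, because the Jacobian $J$ of $C$ has only torsion points. In his work on recovering a variety from its Zariski topology, Koll\'ar conjectured that over any other $K$, ``most'' ample line bundles are not exceptional \cite[\S 2, \emph{Sections with few zeros}]{Kol}. The exceptional line bundles of degree $e$ form a countable union of proper subvarieties of $\Pic^e=\Pic^e(C)$, so the conjecture holds if $K$ is uncountable. Koll\'ar points to $K=\Qb$ as probably the most interesting open case. Over this field, he finds a curve and a line bundle for which all the sections in question have at least two zeros. He also proves the analogous statement for nodal rational curves.

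We prove the conjecture in characteristic zero. The meaning of ``most'' is left open in \cite{Kol}. It cannot refer to a Zariski open set (Example \ref{ex:dense}), so we count rational points. Let $\Gamma$ be a finitely generated abelian group of rank $\rho\geq 1$, and fix a norm on $\Gamma\otimes\bR$. A subset of $\Gamma$ has \emph{density zero} if it has $o(R^\rho)$ elements of norm at most $R$. We fix $p_0\in C(K)$ and identify each $\Pic^e$ with $J$ by $L\mapsto [L]:=L(-ep_0)$. If $(C,p_0)$ is defined over a finitely generated field $F$, then $J(F)$ is finitely generated by the Mordell--Weil--N\'eron theorem.

\begin{THMA}[Section \ref{ssec:curves}]\label{thm:A}
Let $C$ be a smooth projective curve of genus $g\geq 2$ over an algebraically closed field $K$ of characteristic zero.
\begin{enumerate}
\item\label{item:density} There is a finitely generated field of definition $F_0\subseteq K$ of $(C,p_0)$ with the following property. For every finitely generated extension $F\subseteq K$ of $F_0$ and every $e\geq 1$, the exceptional line bundles have density zero in $\Pic^e(F)$.
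\item\label{item:finite} Assume that $K=\Qb$ and $\End(J)=\bZ$. Then for every number field $F$ over which $C$ is defined and every $e\geq 1$, only finitely many elements of $\Pic^e(F)$ are exceptional.
\end{enumerate}
\end{THMA}

The number $g$ in the conjecture is optimal (Example \ref{ex:optimal}), and part \ref{item:finite} fails without an assumption on $J$ (Example \ref{ex:bielliptic}). Note that only $L$ is required to be defined over $F$. The sections and their zeros are taken over $K$.

If $L^{\otimes m}$ has a section with divisor $\sum_{i<g}m_ip_i$, then $[L]=\sum_{i<g}\frac{m_i}{m}[\cO_C(p_i)]$ modulo torsion. Thus we have to study the images of $C^{g-1}\subseteq J^{g-1}$ under infinitely many homomorphisms with bounded rational coefficients. The theorem of Faltings \cite{Fal} deals with one image at a time. The height bounds of R\'emond \cite{Rem2} and Habegger \cite{Hab} allow the homomorphism to vary, but they hold away from the anomalous subvarieties, and for $g\geq 3$ these cover $C^{g-1}$. Our main technical result applies to every subvariety.

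For an abelian variety $A$ over $\Qb$, we equip $A_\bR:=A(\Qb)\otimes\bR$ with a N\'eron--Tate norm. We say that $u\in A_\bR$ is \emph{non-degenerate} if $\theta(u)\neq 0$ for every non-zero $\theta\in\End(A)\otimes\bR$.

\begin{THMA}[Section \ref{ssec:proofB}]\label{thm:B}
Let $A$ and $B$ be abelian varieties over $\Qb$, and let $Z\subseteq B$ be a subvariety. Let $z_n\in Z(\Qb)$ and $\phi_n\in\Hom(B,A)\otimes\bR$ be sequences such that $\phi_n\to 0$ and $\phi_n(z_n)$ converges to a non-degenerate vector of $A_\bR$. Then $\dim Z\geq\dim A$.
\end{THMA}

The points $z_n$ may have unbounded degrees, and need not lie in a group of finite rank. As a result, Theorem \ref{thm:B} also yields truncated open cones in the infinite-dimensional space $J_\bR$ which contain no exceptional line bundles of a given degree (Corollary \ref{cor:cones}).

To prove Theorem \ref{thm:B}, we split $z_n$ into components whose heights have different orders of magnitude, and regard each component as a generic point over the field of numbers of smaller height. We then use the method of Vojta \cite{Voj} and Faltings \cite{Fal} to bound the rank of the approximate linear relations among these components (Proposition \ref{prop:rank}). The inequality which we need (Proposition \ref{prop:vojta}) is close to those of R\'emond \cite{Rem1} and Dill \cite{Dil}, but its hypothesis concerns a single intersection number. Arithmetic bigness is used in Vojta's method by Yuan \cite{Yuan2}. The passage to real homomorphisms comes from \cite{Rem2,Hab}, and ultraproducts with rescaled heights are a standard tool in the theory of globally valued fields \cite{GVF}.

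\smallskip

Koll\'ar also states a stronger conjecture \cite[\S 2]{Kol}. Let $Z_1,\dots,Z_r$ be subvarieties of an abelian variety $A$ with $\sum\dim Z_i<\dim A$. Then for most $P\in A(K)$, the equation $nP=\sum m_iz_i$ should have no solution with $z_i\in Z_i(K)$ and integers $m_i$ and $n\neq 0$. (Solutions with $n=0$ do not involve $P$, and we disregard them.) Here the ratios $m_i/n$ are unbounded, so Theorem \ref{thm:B} does not suffice. A related equation for two curves is studied in \cite{BDK}. We deduce the stronger conjecture from the Zilber--Pink conjecture for abelian varieties. A proof of the latter over $\Qb$ has been announced in the preprint \cite{OAI}, and by \cite{BD} this case implies the general one in characteristic zero.

\begin{THMA}[Section \ref{ssec:abelian}]\label{thm:C}
Let $K$ be an algebraically closed field of characteristic zero, and assume the Zilber--Pink conjecture for abelian varieties over $K$. Let $A$ and $B$ be abelian varieties over $K$, and let $Z\subseteq B$ be a closed subset with $\dim Z<\dim A$. Then there is a finitely generated group $\Gamma_0\subseteq A(K)$ such that for every finitely generated group $\Gamma$ with $\Gamma_0\subseteq\Gamma\subseteq A(K)$, the set
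\[
\{P\in\Gamma : nP\in\phi(Z(K))\text{ for some } n\geq 1\text{ and }\phi\in\Hom(B,A)\}
\]
has density zero in $\Gamma$.
\end{THMA}

Koll\'ar's setting is $B=A^r$ and $Z=\prod Z_i$. Theorem \ref{thm:C} and \cite{OAI} give a second route to Theorem \ref{thm:A}\ref{item:density}. Our proofs of Theorems \ref{thm:A} and \ref{thm:B} are unconditional and do not use \cite{OAI}. We do not settle either conjecture in positive characteristic, where the analogue of Theorem \ref{thm:B} is false (Example \ref{ex:frobenius}).

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects facts on real homomorphisms, the results of Diophantine geometry which we quote, and a lemma on tangent spaces. In Section \ref{sec:vojta} we prove a Vojta inequality and bound the rank of approximate relations. Theorem \ref{thm:B} is proved in Section \ref{sec:limits}, and Theorems \ref{thm:A} and \ref{thm:C} in Section \ref{sec:kollar}. The examples mentioned above are in Section \ref{sec:examples}.

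\subsection*{Notation}
Subvarieties are closed and integral. We view $\Qb$ as a subfield of $\bC$, and write $h$ for the absolute logarithmic Weil height. The height of a non-zero polynomial is the height of the projective point given by its coefficients. For a number field $F$, the symbol $\sum_v$ denotes the sum over its places with weights $[F_v:\bQ_v]/[F:\bQ]$. We put $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise.

Line bundles on abelian varieties and their subvarieties are written additively. A symmetric line bundle $L$ on an abelian variety $A$ over $\Qb$ has a canonical height $\hh_L$, which is a quadratic form on $A_\bR$. For each $A$ we fix an ample symmetric $L$ and put $|u|=\hh_L(u)^{1/2}$. Different choices give equivalent norms. We also fix norms $\|\cdot\|$ on the finite-dimensional spaces $\Hom(B,A)_\bR:=\Hom(B,A)\otimes\bR$. Then $|\phi(u)|=O(\|\phi\|\,|u|)$.

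\section{Preliminaries}\label{sec:prelim}

\subsection{Real homomorphisms}
Let $A$ and $B$ be abelian varieties over $\Qb$. An element $\phi\in\Hom(B,A)_\bR$ induces a linear map $\Lie B\to\Lie A$ of complex Lie algebras, and is determined by it. We denote the rank of this map by $\rk\phi$.

\begin{LEM}[Pseudo-inverses]\label{lem:inverse}
For every $\phi\in\Hom(B,A)_\bR$ there is $\phi^+\in\Hom(A,B)_\bR$ such that $\phi\phi^+\phi=\phi$. The kernel of $1-\phi\phi^+$ on $\Lie A$ equals $\phi(\Lie B)$.
\end{LEM}
\begin{proof}
The algebra $\End(A\times B)_\bR$ is semisimple, so it contains an element $\chi$ with $\phi\chi\phi=\phi$. Let $\phi^+$ be the component of $\chi$ in $\Hom(A,B)_\bR$. Then $\phi\phi^+$ is an idempotent with the same image as $\phi$.
\end{proof}

\begin{LEM}[Non-degenerate points]\label{lem:nondeg}
An abelian variety $A$ over an algebraically closed field $K$ of characteristic zero has a $K$-point which is killed by no non-zero endomorphism. If $K=\Qb$, the image of such a point in $A_\bR$ is non-degenerate.
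\end{LEM}
\begin{proof}
We can assume that $A=\prod A_i^{n_i}$, where the $A_i$ are simple and pairwise non-isogenous. By \cite[Theorem 10.1]{FJ}, each $A_i(K)$ has infinite rank, so it contains $n_i$ points which are independent over $\End(A_i)$. Take these as the coordinates of a point $P$. The map $\End(A)\to A(K)$, $\theta\mapsto\theta(P)$, is injective, and it stays injective after tensoring with $\bR$.
\end{proof}

\subsection{Small sections and the product theorem}
We use adelic metrics in the sense of \cite{Zha}. Arithmetic intersection numbers are divided by the degree of the ground field. A rigidified symmetric line bundle $L$ on an abelian variety has a canonical adelic metric, with height function $\hh_L$; we write $\ol L$ for the metrised bundle. The assignment $L\mapsto\ol L$ commutes with sums and with pullbacks by homomorphisms. If $L$ is ample, then $\ol L$ is nef. Intersection numbers of nef adelic line bundles are non-negative.

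\begin{THM}[Yuan, Zhang]\label{thm:arakelov}
Let $X$ be a geometrically integral projective variety of dimension $d$ over a number field. Let $\ol E$ and $\ol G$ be nef adelic line bundles on $X$, with $E$ and $G$ ample.
\begin{enumerate}
\item\label{item:yuan} If $\ol E^{d+1}>(d+1)\ol E^d\cdot\ol G$, then a positive multiple of $\ol E-\ol G$ has a non-zero section whose supremum norm is at most $1$ at every place.
\item\label{item:zhang} If the algebraic points of $\ol E$-height at most $c$ are Zariski dense in $X$, then $\ol E^{d+1}\leq (d+1)cE^d$.
\end{enumerate}
\end{THM}

Part \ref{item:yuan} is \cite[Theorem 2.2]{Yuan1}; see \cite[Theorem 5.2.2]{YZ} for the adelic version. Part \ref{item:zhang} is contained in \cite[Theorem 1.10]{Zha}.

Let $Q\neq 0$ be a form of multidegree $(e_1,\dots,e_s)$ on $\bP^{d_1}\times\dots\times\bP^{d_s}$, with all $e_j\geq 1$. Let $p=(p_1,\dots,p_s)$ be a point, and expand $Q$ as $\sum c_\kappa T_1^{\kappa_1}\cdots T_s^{\kappa_s}$, where $T_j$ is a system of affine coordinates centred at $p_j$. The \emph{index} of $Q$ at $p$ is the minimum of $\sum_j|\kappa_j|/e_j$ over all $\kappa$ with $c_\kappa\neq 0$.

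\begin{THM}[Faltings' product theorem]\label{thm:product}
For all $d_1,\dots,d_s\geq 1$ and $\varepsilon>0$ there is a constant $c$ with the following property. Let $Q$ and $p$ be as above and defined over $\Qb$. Assume that $e_j\geq ce_{j+1}$ for all $j<s$, and that the index of $Q$ at $p$ is at least $\varepsilon$. Then for some $j$ there is a non-zero form $Q'$ on $\bP^{d_j}$ over $\Qb$ such that
\[
Q'(p_j)=0,\qquad \deg Q'\leq c,\qquad e_jh(Q')\leq c\,(h(Q)+e_1+\dots+e_s).
\]
\end{THM}

This is due to Faltings \cite[\S 3]{Fal}. The explicit version \cite[\S 1, Corollary]{Eve} gives a proper subvariety of some $\bP^{d_j}$ through $p_j$ whose degree and height satisfy such bounds, and $Q'$ is obtained by specialising its Chow form. The case $s=1$ follows from the case $s=2$: multiply a high power of $Q$ by a coordinate on an extra factor $\bP^1$, and choose a point of sufficiently large height on that factor.

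\subsection{Tangent spaces of products}
The next lemma is a form of Ax's theorem \cite{Ax} adapted to products. Its proof is the usual argument with the Gauss map, cf.\ \cite{Deb}. For a smooth point $x$ of a subvariety $X$ of an abelian variety $B$, we identify $T_xX$ with a subspace of $\Lie B$.

\begin{LEM}\label{lem:tangent}
Let $X_j\subseteq B_j$, $j=1,\dots,s$, be subvarieties of complex abelian varieties. Put $X=\prod X_j$ and $B=\prod B_j$, and let $U\subseteq\Lie B$ be a complex subspace. Then there are abelian subvarieties $B_j'\subseteq B_j$ such that for $B'=\prod B_j'$ and general $x\in X$ we have
\[
\Lie B'\subseteq U+T_xX\qquad\text{and}\qquad (U+\Lie B')\cap T_xX\subseteq\Lie B'.
\]
\end{LEM}
\begin{proof}
Let $B_j'$ be the largest abelian subvariety of $B_j$ whose Lie algebra lies in $U+T_xX$ for general $x$. Then the first inclusion holds. Put $U'=U+\Lie B'$. Let $X^\circ$ be a smooth dense open subset of $X$ on which
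\[
\gamma(x):=U+T_xX=U'+T_xX
\]
has constant dimension, so that $\gamma$ is a morphism to a Grassmannian. Each $B_j$ has countably many abelian subvarieties. Hence for a very general $x\in X^\circ$, every abelian subvariety of $B_j$ whose Lie algebra lies in $\gamma(x)$ is contained in $B_j'$. Fix such an $x$.

Near $x$, the holomorphic map $X^\circ\to\Lie B/U'$, $y\mapsto\log(y-x)$, has constant rank. Its image is locally a submanifold, whose tangent space at the image of $y$ is $\gamma(y)/U'$. Thus $\gamma$ is constant on the local fibre through $x$. This fibre is a connected manifold with tangent space $U'\cap T_xX$ at $x$. Let $W$ be its Zariski closure in $X^\circ$. Then $W$ is irreducible and $\gamma$ is constant on $W$.

Let $p_j\colon B\to B_j$ be the projection. Since $X$ is a product, for every smooth point $y$ of $W$ we have
\[
p_j(T_yW)\subseteq T_{y_j}X_j\subseteq T_yX\subseteq\gamma(y)=\gamma(x).
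\]
Let $D_j\subseteq B_j$ be the abelian subvariety generated by $p_j(W-x)$. For large $k$, the map $W^{2k}\to D_j$ given by $(y^{(i)})\mapsto\sum(-1)^ip_j(y^{(i)})$ is dominant. By generic smoothness, the spaces $p_j(T_yW)$ span $\Lie D_j$. Hence $D_j\subseteq B_j'$ for all $j$, so $W\subseteq x+B'$ and $U'\cap T_xX\subseteq\Lie B'$. This inclusion is a closed condition on $x\in X^\circ$, so it holds on all of $X^\circ$.
\end{proof}

\section{Points with heights of different orders}\label{sec:vojta}

\subsection{Scales}\label{ssec:scales}
Fix a non-principal ultrafilter on a countable set $I$. In this section, limits, the symbols $O$, $o$, $\asymp$, and the phrase ``for almost all $n\in I$'' refer to this ultrafilter. We often omit the index $n$. Let $\Omega$ be the ultrapower of $\Qb$. It is an algebraically closed field of cardinality at most that of $\bC$, and we fix an embedding $\Omega\subseteq\bC$ over $\Qb$.

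Let $B$ be an abelian variety over $\Qb$. A point $x\in B(\Omega)$ is given by a family of points $x_n\in B(\Qb)$. A subvariety $X\subseteq B_\Omega$ is defined over a finitely generated $\Qb$-subalgebra of $\Omega$. The inclusion of this algebra in $\Omega$ is given by a family of homomorphisms to $\Qb$, and each non-zero element has non-zero image for almost all $n$. Hence $X$ specialises to subvarieties $X_n\subseteq B$. For almost all $n$, they share with $X$ any given constructible property, and also the intersection numbers with given line bundles on $B$.

A \emph{scale} is a family $H=(H_n)$ of positive real numbers tending to infinity. Put
\[
\Omega_H=\{a\in\Omega : h(a_n)=o(H_n)\}.
\]
The usual bounds for the heights of sums, products and roots of polynomials show that $\Omega_H$ is an algebraically closed field containing $\Qb$. Likewise, the elements of height $O(H)$ form a field. A point $x\in B(\Omega)$ is defined over $\Omega_H$ if and only if $|x|^2=o(H)$.

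\begin{DEF}\label{def:separated}
Let $B=B_1\times\dots\times B_s$ be a product of abelian varieties over $\Qb$. We say that $x=(x_1,\dots,x_s)\in B(\Omega)$ is \emph{separated}, with scales $H_1,\dots,H_s$, if $|x_j|^2\asymp H_j$ for all $j$ and $H_j=o(H_{j+1})$ for all $j<s$. Its \emph{direction} is the bounded family
\[
w=\big(x_1/\sqrt{H_1},\dots,x_s/\sqrt{H_s}\big)
\]
of vectors in $B_\bR$. Its \emph{locus} is $X=X_1\times\dots\times X_s\subseteq B_\Omega$, where $X_j$ is the smallest subvariety of $B_j$ defined over $\Omega_{H_j}$ which contains $x_j$. We say that $x$ is \emph{pure} if $|q(x_j)|\asymp|x_j|$ for every $j$ and every non-zero homomorphism $q$ from $B_j$ to an abelian variety.
\end{DEF}

Each $X_j$ has positive dimension, since $x_j$ is not defined over $\Omega_{H_j}$.

\begin{LEM}[Splitting by height]\label{lem:splitting}
Let $B$ be an abelian variety over $\Qb$, and let $z\in B(\Omega)$.
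\begin{enumerate}
\item\label{item:split} There is an isogeny $B\to B_0\times\dots\times B_s$, $s\geq 0$, which maps $z$ to a point $(x_0,\dots,x_s)$ such that $|x_0|=O(1)$ and $(x_1,\dots,x_s)$ is separated and pure.
\item\label{item:dim} If $z$ lies on a subvariety $Z\subseteq B$ defined over $\Qb$, then for any such isogeny the locus of $(x_1,\dots,x_s)$ has dimension at most $\dim Z$.
\end{enumerate}
\end{LEM}
\begin{proof}
\ref{item:split} We use induction on $\dim B$. If $|z|=O(1)$, take $s=0$. Otherwise $|z|\to\infty$. Let $B'\subseteq B$ be an abelian subvariety of least dimension such that the image $z'$ of $z$ in $B/B'$ satisfies $|z'|=o(|z|)$. Then $B'\neq 0$. Complete the quotient map to an isogeny $B\to (B/B')\times B'$, and let $(z',x)$ be the image of $z$. We have $|x|\asymp|z|$.

Suppose that $|q(x)|=o(|x|)$ for some non-zero $q\colon B'\to B''$. Let $D$ be the identity component of the kernel of $B\to (B/B')\times B''$. Then $\dim D<\dim B'$, and the image of $z$ in $B/D$ has norm $o(|z|)$, a contradiction. So we can take $B'$ as the last factor and apply the inductive hypothesis to $z'$.

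\ref{item:dim} The points $x_0,\dots,x_{j-1}$ are defined over $\Omega_{H_j}$. Hence $\dim X_j$ is at most the transcendence degree of $\Qb(x_0,\dots,x_j)$ over $\Qb(x_0,\dots,x_{j-1})$. Now sum over $j$.
\end{proof}

\subsection{A Vojta inequality}

\begin{PROP}\label{prop:vojta}
Let $x\in B(\Omega)$ be separated, with $s\geq 1$. Let $w$ be its direction, let $X$ be its locus, and put $d=\dim X$. Let $E$ and $G$ be ample symmetric line bundles on $B$ such that
\begin{equation}\label{eq:siu}
(E^d-d\,E^{d-1}\cdot G)\cdot X>0.
\end{equation}
Then $\lim\hh_{E-G}(w)\geq 0$.
\end{PROP}
\begin{proof}
Put $M=E-G$, and suppose that $\lim\hh_M(w)=-\delta<0$. Put $H=H_s^2$ and $a_j=\lceil\sqrt{H/H_j}\,\rceil$, and let $\mu$ be the endomorphism of $B$ which multiplies $B_j$ by $a_j$. These depend on $n$. We have $a_j^2H_j/H\to 1$, so
\begin{equation}\label{eq:weights}
a_j^2=o(H),\qquad a_j/a_{j+1}\to\infty,\qquad \hh_M(\mu x)=-\delta H+o(H).
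\end{equation}

\emph{Step 1: coordinates.}
Put $d_j=\dim X_j$. Let $L_j$ be a very ample symmetric line bundle on $B_j$, and let $N$ be the sum of the pullbacks of the $L_j$ to $B$. Since $\Qb$ is infinite, we can choose a basis $Y_{j,0},Y_{j,1},\dots$ of $H^0(B_j,L_j)$ over $\Qb$ whose first $d_j+1$ members have no common zero on $X_j$. They define a finite surjective morphism $\pi_j\colon X_j\to\bP^{d_j}$. Put $y_{j,l}=Y_{j,l}/Y_{j,0}$ and $t_j=(y_{j,1},\dots,y_{j,d_j})$.

The point $x_j$ is generic on $X_j$ over the field $\Omega_{H_j}$, which has characteristic zero. This has three consequences.
\begin{enumerate}[(i)]
\item\label{item:generic} No non-zero form with coefficients in $\Omega_{H_j}$ vanishes at $\pi_j(x_j)$.
\item\label{item:etale} The morphism $\pi_j$ is \'etale over a neighbourhood of $\pi_j(x_j)$. In particular, $T_j:=t_j-t_j(x_j)$ is a system of local parameters at $x_j$.
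\item\label{item:monic} Each $Y_{j,l}$ satisfies on $X_j$ a homogeneous equation $P_{j,l}(Y_{j,0},\dots,Y_{j,d_j},Y_{j,l})=0$ over $\Omega_{H_j}$, which is monic in the last variable, and whose derivative in that variable is non-zero at $x_j$.
\end{enumerate}
In \ref{item:monic} one takes the minimal polynomial. From now on we work with the specialisations of these objects for almost all $n$. They satisfy \ref{item:etale} and \ref{item:monic}, and they are defined over a number field depending on $n$. All implied constants are independent of $n$.

The monic equations give numbers $\Theta_{j,v}\geq 1$ such that
\begin{equation}\label{eq:theta}
\max_l|Y_{j,l}|_v\leq\Theta_{j,v}\max_{l\leq d_j}|Y_{j,l}|_v\ \text{ on }X_j(\bC_v),\qquad \sum\nolimits_v\log\Theta_{j,v}=o(H_j).
\end{equation}

Next we bound the Taylor series $\eta$ of $y_{j,l}-y_{j,l}(x_j)$ in $T_j$. Dehomogenise the equation in \ref{item:monic} and divide it by its derivative at $x_j$. It takes the form $\eta=S_{j,l}(T_j,\eta)$, where every monomial of the polynomial $S_{j,l}$ is divisible by $\eta^2$ or by one of the variables $T_j$. The coefficients of $S_{j,l}$ lie in $\Omega_{H_j}(x_j)$, so they have height $O(H_j)$. Let $\|S_{j,l}\|_v$ be the sum of their absolute values if $v$ is archimedean, and the maximum otherwise. Put $\Lambda_{j,v}=\max_l\max\{1,\|S_{j,l}\|_v\}$. Then
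\begin{equation}\label{eq:lambda}
\sum\nolimits_v\log\Lambda_{j,v}=O(H_j).
\end{equation}
Write $\Lambda=\Lambda_{j,v}$, and define the norm of a series $\sum c_\kappa T_j^\kappa$ as the sum, respectively the supremum, of the numbers $|c_\kappa|_v\Lambda^{-2|\kappa|}$. This norm is submultiplicative. If $\eta'$ has norm at most $\Lambda^{-1}$, then $S_{j,l}(T_j,\eta')$ has norm at most $\Lambda\cdot\Lambda^{-2}$. The series $\eta$ is the formal limit of the iteration $\eta'\mapsto S_{j,l}(T_j,\eta')$ started at $0$, so its norm is at most $\Lambda^{-1}\leq 1$. Therefore the Taylor series of the $y_{j,l}$ converge on the polydisc $|T_j|_v<\Lambda_{j,v}^{-2}$ and map it to $X_j$. Since $y_{j,0}=1$, on this polydisc we have
\begin{equation}\label{eq:disc}
\max_l|y_{j,l}|_v\leq 2^{\epsilon_v}\max_l|y_{j,l}(x_j)|_v.
\end{equation}

\emph{Step 2: a small section.}
Fix an integer $b$ such that $bN-E$, $bN-G$ and $bN-M$ are very ample. Let $\ol E_\mu$, $\ol G_\mu$, $\ol N_\mu$ be the restrictions to $X$ of $\mu^*\ol E$, $\mu^*\ol G$, $\mu^*\ol N$. The cycle $\mu_*[X]$ is homologous to $D[X]$, where $D=\prod a_j^{2d_j}$. So pulling back by $\mu$ multiplies geometric intersection numbers on $X$ by $D$.

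The points of $X$ at which all the coordinates $t_j$ are roots of unity are Zariski dense. By \eqref{eq:theta}, their $\ol N_\mu$-height is at most $\sum_ja_j^2\cdot o(H_j)=o(H)$. Theorem \ref{thm:arakelov}\ref{item:zhang} now gives
\[
\ol E_\mu^d\cdot\ol G_\mu\leq b^{d+1}\ol N_\mu^{d+1}=o(DH).
\]
For $\tau>0$, let $\ol E_\mu(\tau)$ be the nef bundle obtained by multiplying the archimedean metrics of $\ol E_\mu$ by $\exp(-\tau)$. Since $\ol E_\mu^{d+1}\geq 0$, we have
\[
\ol E_\mu(\tau)^{d+1}-(d+1)\ol E_\mu(\tau)^d\cdot\ol G_\mu\geq(d+1)\Big(\tau D\,(E^d-d\,E^{d-1}\cdot G)\cdot X-\ol E_\mu^d\cdot\ol G_\mu\Big).
\]
By \eqref{eq:siu}, the right-hand side is positive for some $\tau=o(H)$. Theorem \ref{thm:arakelov}\ref{item:yuan} yields an integer $k\geq 1$, depending on $n$, and a non-zero section $\sigma\in H^0(X,k\mu^*M)$ whose canonical norm at each place $v$ is at most $\exp(\epsilon_vk\tau)$.

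Fix a basis $(\xi_i)$ of $H^0(B,bN-M)$, numbered so that $\xi_0(\mu x)\neq 0$. Put $e_j=kba_j^2$. Then $\sigma_i:=\sigma\cdot(\mu^*\xi_i)^k$ is a section on $X$ of $kb\,\mu^*N\cong\sum_je_jL_j$, and this isomorphism respects the canonical metrics. The logarithms of the supremum norms of the $\xi_i$ are bounded by constants whose sum over $v$ is $O(1)$. The same holds for the logarithm of the ratio of the canonical metric on $L_j$ to the metric given by $\max_l|Y_{j,l}|_v$. Hence there are numbers $\beta_v$ such that on $X(\bC_v)$, for all $i$,
\begin{equation}\label{eq:beta}
|\sigma_i|_v\leq\exp(\beta_v)\prod_j\max_l|Y_{j,l}|_v^{e_j},\qquad \sum\nolimits_v\beta_v=k\tau+O\Big(\sum_je_j\Big)=o(kH).
\end{equation}

\emph{Step 3: the section has large index at $x$.}
Expand $f_i=\sigma_i/\prod_jY_{j,0}^{e_j}$ at $x$ as $\sum_\kappa c_{i,\kappa}T_1^{\kappa_1}\cdots T_s^{\kappa_s}$. We have $f_0\neq 0$ because $X$ is integral. Among the $\kappa$ with $c_{0,\kappa}\neq 0$, choose one for which $\iota:=\sum_j|\kappa_j|/e_j$ is minimal. Since $f_i=f_0\cdot\mu^*(\xi_i/\xi_0)^k$, minimality gives $c_{i,\kappa}=c_{0,\kappa}\cdot(\xi_i/\xi_0)^k(\mu x)$. By \eqref{eq:weights}, the projective point $c=(c_{i,\kappa})_i$ therefore has height
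\begin{equation}\label{eq:lower}
h(c)=k\,\hh_{bN-M}(\mu x)+O(k)=\sum_je_jh(x_j)+\delta kH+o(kH).
\end{equation}
Here $h(x_j)=\hh_{L_j}(x_j)+O(1)$ is the Weil height in the coordinates $Y_{j,l}$.

On the other hand, \eqref{eq:disc}, \eqref{eq:beta} and Cauchy's inequalities give
\[
\log|c_{i,\kappa}|_v\leq\beta_v+\sum_je_j\Big(\epsilon_v\log 2+\log\max_l|y_{j,l}(x_j)|_v\Big)+2\sum_j|\kappa_j|\log\Lambda_{j,v}.
\]
Take the maximum over $i$ and sum over $v$. Using \eqref{eq:lambda} and $e_jH_j=O(kH)$, we get
\[
h(c)\leq\sum_je_jh(x_j)+o(kH)+O(\iota kH).
\]
Comparing this with \eqref{eq:lower}, we find a constant $\iota_0>0$ such that $\iota\geq\iota_0$ for almost all $n$.

\emph{Step 4: the product theorem.}
Let $\Delta$ be the degree of $\pi=\prod\pi_j\colon X\to\prod\bP^{d_j}$. It is independent of $n$. Since the target is normal, the norm of $\sigma_0$ along $\pi$ is a non-zero form $Q$ of multidegree $(\Delta e_1,\dots,\Delta e_s)$. By \ref{item:etale}, the expansion of $Q$ at $\pi(x)$ is a product of $\Delta$ power series, one of which is $f_0$. So the index of $Q$ at $\pi(x)$ is at least $\iota_0/\Delta$.

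At a general point, the value of $Q$ is the product of the values of $\sigma_0$ at the $\Delta$ preimages. By \eqref{eq:theta}, \eqref{eq:beta} and continuity, whenever all the homogeneous coordinates have absolute value $1$ we have
\[
\log|Q|_v\leq\Delta\Big(\beta_v+\sum_je_j\log\Theta_{j,v}\Big).
\]
The coefficients of $Q$ satisfy the same bound, so $h(Q)=o(kH)$.

Since $e_j/e_{j+1}\to\infty$, Theorem \ref{thm:product} applies for almost all $n$. It gives an index $j$ and a non-zero form $Q'$ of bounded degree which vanishes at $\pi_j(x_j)$ and satisfies $h(Q')=o(kH/e_j)=o(H_j)$. For almost all $n$, the index $j$ and the degree of $Q'$ are the same. Scale each $Q'$ so that one of its coefficients is $1$. Then these forms define a non-zero form over $\Omega_{H_j}$ vanishing at $\pi_j(x_j)$, contrary to \ref{item:generic}.
\end{proof}

\begin{COR}\label{cor:immersion}
Let $x$, $w$ and $X$ be as in Proposition \ref{prop:vojta}, and let $A$ be an abelian variety over $\Qb$. If $\psi\in\Hom(B,A)_\bR$ is injective on the tangent space to $X$ at a general complex point, then $\lim|\psi(w)|>0$.
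\end{COR}
\begin{proof}
Let $L$ and $N$ be the line bundles defining the norms on $A_\bR$ and $B_\bR$. The real class $\psi^*L$ is represented by a semipositive invariant form, which is positive on a dense open subset of $X(\bC)$. Hence $(\psi^*L)^d\cdot X>0$. Fix a rational $\varepsilon>0$ such that $E=\psi^*L+\varepsilon N$ and $G=2\varepsilon N$ satisfy \eqref{eq:siu}. The inequality persists if we replace $\psi$ by a nearby $\psi'\in\Hom(B,A)\otimes\bQ$. After clearing denominators, Proposition \ref{prop:vojta} gives $\lim|\psi'(w)|^2\geq\varepsilon\lim|w|^2>0$. Since $w$ is bounded, we can let $\psi'$ tend to $\psi$.
\end{proof}

\subsection{The rank of an approximate relation}

\begin{PROP}\label{prop:rank}
Let $x\in B(\Omega)$ be separated and pure, with direction $w$ and locus $X$. Let $A$ be an abelian variety over $\Qb$. If $\psi\in\Hom(B,A)_\bR$ satisfies $\psi(w)\to 0$, then $\rk\psi\leq\dim X$.
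\end{PROP}
\begin{proof}
Suppose that $\rk\psi>\dim X$. Apply Lemma \ref{lem:tangent} to $X$ and the kernel $U\subseteq\Lie B$ of $\psi$. The resulting subvariety $B'=\prod B_j'$ is defined over $\Qb$, like every abelian subvariety of $B$. Let $q\colon B\to B/B'$ be the quotient map. By Lemma \ref{lem:inverse} applied to $\psi|_{B'}$, there is $\theta\in\End(A)_\bR$ whose kernel on $\Lie A$ is $\psi(\Lie B')$. Then $\theta\psi$ has kernel $U+\Lie B'$, and $\theta\psi=\ol\psi q$ for some $\ol\psi\in\Hom(B/B',A)_\bR$.

The first inclusion of Lemma \ref{lem:tangent} gives $\dim\psi(\Lie B')\leq\dim X<\rk\psi$, so $B'\neq B$. At a general point $q(y)$, the tangent space to $q(X)$ is the image of $T_yX$. The second inclusion says that $\ol\psi$ is injective on it.

Omit the trivial factors from $B/B'=\prod B_j/B_j'$. Since $x$ is pure, the point $q(x)$ is separated, and the remaining factors keep their scales. Its direction is $q(w)$ and its locus is $q(X)$. Corollary \ref{cor:immersion} gives $\lim|\ol\psi q(w)|>0$. But $\ol\psi q(w)=\theta\psi(w)\to 0$, a contradiction.
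\end{proof}

\section{Images of a subvariety under real homomorphisms}\label{sec:limits}

\subsection{Non-degenerate limits}\label{ssec:proofB}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Put $g=\dim A$ and $u=\lim\phi_n(z_n)$, and suppose that $\dim Z\leq g-1$. Fix a non-principal ultrafilter on $\bN$. By Lemma \ref{lem:splitting}\ref{item:split}, after replacing $B$ by an isogenous variety we can assume that $B=B_0\times B_+$ and $z_n=(x_{0,n},x_n)$. Here $|x_0|=O(1)$, and $x$ is a separated, pure point of $B_+=B_1\times\dots\times B_s$. Let $H_1,\dots,H_s$ be its scales and $w$ its direction. Define $\Phi_n\in\Hom(B_+,A)_\bR$ by $\Phi_n|_{B_j}=\sqrt{H_{j,n}}\,\phi_n|_{B_j}$. Since $\phi_n\to 0$, we have
\begin{equation}\label{eq:limit}
\Phi_n(w_n)=\phi_n(z_n)-\phi_n(x_{0,n},0)\longrightarrow u.
\end{equation}
In particular $s\geq 1$. The family $\Phi_n$ may be unbounded.

We now take $m=g+1$ copies of these data. Give $I=\bN^m$ the ultrafilter whose limits are the iterated limits $\lim_{n_1}\cdots\lim_{n_m}$. For $\mathbf n=(n_1,\dots,n_m)\in I$, put
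\[
\mathbf x=(x_{n_1},\dots,x_{n_m}),\qquad \mathbf w=(w_{n_1},\dots,w_{n_m}),\qquad \Psi_{\mathbf n}=\Phi_{n_1}\times\dots\times\Phi_{n_m}\in\Hom(B_+^m,A^m)_\bR.
\]
The limit in $n_{i+1}$ is taken before the limit in $n_i$, so $H_{s,n_i}=o(H_{1,n_{i+1}})$. Hence $\mathbf x$ is a separated, pure point of $B_+^m$, with $ms$ factors and direction $\mathbf w$. By Lemma \ref{lem:splitting}\ref{item:dim}, applied to each copy, its locus has dimension at most $m(g-1)$.

The set $\mathfrak a=\{\alpha\in\End(B_+^m)_\bR:\alpha(\mathbf w)\to 0\}$ is a left ideal in a semisimple algebra, so it is generated by an idempotent $\varpi$. Proposition \ref{prop:rank} gives $\rk\varpi\leq m(g-1)$. Let $\chi_{\mathbf n}\in\Hom(A\times B_+^m,A^m)_\bR$ be the diagonal embedding on $A$ and $\Psi_{\mathbf n}\varpi$ on $B_+^m$. Then
\[
\rk\chi_{\mathbf n}\leq g+m(g-1)<mg,
\]
so $1-\chi_{\mathbf n}\chi_{\mathbf n}^+\neq 0$. Composing this element with a suitable projection $A^m\to A$ and rescaling, we obtain $\theta_{\mathbf n}=(\theta_{\mathbf n,1},\dots,\theta_{\mathbf n,m})\in\Hom(A^m,A)_\bR$ such that
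\[
\|\theta_{\mathbf n}\|=1,\qquad \theta_{\mathbf n}(u,\dots,u)=0,\qquad \theta_{\mathbf n}\Psi_{\mathbf n}\varpi=0.
\]
Put $\lambda_{\mathbf n}=\theta_{\mathbf n}\Psi_{\mathbf n}$. Then $\lambda_{\mathbf n}\varpi=0$, and $\lambda_{\mathbf n}(\mathbf w)\to 0$ by \eqref{eq:limit}.

We claim that $\lambda_{\mathbf n}\to 0$. Suppose not, and let $\lambda=\lim\lambda_{\mathbf n}/\|\lambda_{\mathbf n}\|$. Then $\lambda\neq 0$ and $\lambda\varpi=0$. Moreover $\lambda(\mathbf w)\to 0$, because $\mathbf w$ is bounded. So $\lambda^+\lambda\in\mathfrak a$, and therefore $\lambda^+\lambda=\lambda^+\lambda\varpi=0$. This gives $\lambda=\lambda\lambda^+\lambda=0$, a contradiction.

The claim means that $\theta_{\mathbf n,i}\Phi_{n_i}\to 0$ for every $i$. Put $\theta_i=\lim\theta_{\mathbf n,i}\in\End(A)_\bR$. By \eqref{eq:limit},
\[
\theta_i(u)=\lim\theta_{\mathbf n,i}\Phi_{n_i}(w_{n_i})=0.
\]
Since $u$ is non-degenerate, all the $\theta_i$ vanish. This contradicts $\|\theta_{\mathbf n}\|=1$.
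\end{proof}

\subsection{A height bound}
For a non-zero abelian variety $A$ over $\Qb$ and $u\in A_\bR$, put
\[
\nu(u)=\min\{|\theta(u)| : \theta\in\End(A)_\bR,\ \|\theta\|=1\}.
\]
Thus $u$ is non-degenerate if and only if $\nu(u)>0$. If $\End(A)=\bZ$, then $\nu(u)$ is a constant multiple of $|u|$.

\begin{COR}\label{cor:bound}
Let $A$ and $B$ be abelian varieties over $\Qb$, let $Z\subseteq B$ be a subvariety with $\dim Z<\dim A$, and let $V\subseteq A_\bR$ be a finite-dimensional subspace. Then there is a constant $c$ such that $\nu(\phi(z))\leq c\|\phi\|$ for all $z\in Z(\Qb)$ and $\phi\in\Hom(B,A)_\bR$ with $\phi(z)\in V$.
\end{COR}
\begin{proof}
Put $\mathcal R=\End(A)_\bR$. Enlarging $V$, we can assume that it is an $\mathcal R$-module. Suppose that there are $u_n=\phi_n(z_n)\in V$ with $\nu(u_n)>n\|\phi_n\|$. The submodules $\mathcal Ru_n\subseteq V$ are free of rank one. After passing to a subsequence, they converge in the Grassmannian of $V$ to a submodule $W$. By continuity, every element of $\mathcal R$ has the same trace on $W$ as on $\mathcal R$. As $\mathcal R$ is semisimple, $W$ is free of rank one, so it is generated by a non-degenerate vector $u$.

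Choose $\alpha_n\in\mathcal R$ with $\alpha_n(u_n)\to u$. Then $\|\alpha_n\|\,\nu(u_n)\leq|\alpha_n(u_n)|$ is bounded, so $\alpha_n\phi_n\to 0$. Since $\alpha_n\phi_n(z_n)\to u$, this contradicts Theorem \ref{thm:B}.
\end{proof}

\section{Koll\'ar's conjectures}\label{sec:kollar}

\subsection{Line bundles on curves}\label{ssec:curves}
Embed $C$ in $J$ by $p\mapsto[\cO_C(p)]$, and put $Z=C^{g-1}\subseteq J^{g-1}$. Let $L$ be an exceptional line bundle of degree $e$. Then $L^{\otimes m}\cong\cO_C(\sum_{i=1}^{g-1}m_ip_i)$ for some $m\geq 1$ and $m_i\geq 0$ with $\sum m_i=me$. Hence in $J(K)\otimes\bQ$ we have
\begin{equation}\label{eq:exceptional}
[L]=\phi(z),\qquad\text{where } z=(p_i)_i\in Z(K)\ \text{ and }\ \phi=(m_i/m)_i\in[0,e]^{g-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:A}]
\ref{item:finite} Enlarging $F$, we can assume that $p_0\in C(F)$. Apply Corollary \ref{cor:bound} to $V=J(F)\otimes\bR$. By \eqref{eq:exceptional}, the exceptional elements of $\Pic^e(F)$ have bounded height. By Northcott's theorem there are finitely many of them.

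\ref{item:density} We first specialise to $\Qb$. The pointed curve $(C,p_0)$ has a smooth projective model over a finitely generated $\Qb$-subalgebra of $K$. Choose a $\Qb$-homomorphism from this algebra to $\Qb$, and extend it to a valuation ring $\cO$ of $K$ with residue field $\Qb$. Let $C_0$ be the special fibre and $J_0$ its Jacobian. Reduction is a homomorphism $J(K)\to J_0(\Qb)$ which maps $C(K)$ into $C_0(\Qb)$. It is surjective, because $\cO$ is henselian and the relative Jacobian is smooth. For $P\in J(K)$, let $\ol P\in(J_0)_\bR$ be the class of its reduction.

By Lemma \ref{lem:nondeg}, there is $\gamma\in J(K)$ such that $\ol\gamma$ is non-degenerate. Let $F_0$ be a finitely generated field of definition of $C$, $p_0$ and $\gamma$. Fix $F$ and $e$ as in the statement. Put $\Gamma=J(F)$, and let $\rho\geq 1$ be its rank.

Let $\theta_1,\dots,\theta_r$ be a basis of $\End(J_0)$, and consider the Gram determinant
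\[
f(P)=\det\big(\langle\theta_i\ol P,\theta_j\ol P\rangle\big)_{1\leq i,j\leq r}
\]
of the N\'eron--Tate pairing. It is a homogeneous polynomial of degree $2r$ on $\Gamma\otimes\bR$, and $f(\gamma)>0$.

Let $L\in\Pic^e(F)$ be exceptional, and assume that $P=[L]$ has norm at most $R$. Reduce the relation \eqref{eq:exceptional}, and apply Corollary \ref{cor:bound} to $C_0^{g-1}$ and the span of the reduction of $\Gamma$. We get $\nu(\ol P)=O(1)$, with a constant independent of $L$ and $R$. So the smallest eigenvalue of the Gram matrix is $O(1)$. The other eigenvalues are $O(R^2)$, and therefore
\begin{equation}\label{eq:gram}
f(P)=O(R^{2r-2}).
\end{equation}

The elements of $\Gamma$ of norm at most $R$ lie in $O(R^{\rho-1})$ cosets of $\bZ\gamma$. On a coset $P_1+\bZ\gamma$, the function $t\mapsto f(P_1+t\gamma)$ is a polynomial of degree $2r$ with leading coefficient $f(\gamma)$. Thus \eqref{eq:gram} forces $t$ to lie within $O(R^{1-1/r})$ of one of its $2r$ complex roots. In total, there are $O(R^{\rho-1/r})$ exceptional elements of norm at most $R$.
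\end{proof}

The next statement puts no restriction on the number field over which $L$ is defined.

\begin{COR}[Cones without exceptional line bundles]\label{cor:cones}
Assume that $K=\Qb$, and let $u\in J_\bR$ be non-degenerate. Then there is $\varepsilon>0$ such that no exceptional line bundle $L$ satisfies $\big|[L]-tu\big|<\varepsilon t$ for a real number $t>\varepsilon^{-1}\deg L$.
\end{COR}
\begin{proof}
Otherwise there are exceptional $L_n$ and numbers $t_n>n\deg L_n$ with $[L_n]/t_n\to u$. Write $[L_n]=\phi_n(z_n)$ as in \eqref{eq:exceptional}. Then $\phi_n/t_n\to 0$, contrary to Theorem \ref{thm:B}.
\end{proof}

\subsection{Points on abelian varieties}\label{ssec:abelian}
A \emph{torsion coset} is a translate of an abelian subvariety by a torsion point. We use the Zilber--Pink conjecture in the following form.

\begin{itemize}
\item[(ZP)] Let $Y$ be a subvariety of an abelian variety over $K$, and let $G$ be the smallest torsion coset containing $Y$. Then the points of $Y$ which lie on torsion cosets $G'\subseteq G$ with $\dim G-\dim G'>\dim Y$ are not Zariski dense in $Y$.
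\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\Gamma\subseteq A(K)$ be finitely generated, and let $\Sigma\subseteq\Gamma$ be the set in the statement. For $y\in B(K)$, let $V_y\subseteq A(K)\otimes\bQ$ be the span of the images of $y$ under $\Hom(B,A)$. Its dimension is at most the rank $r$ of $\Hom(B,A)$. Let $\Sigma_y$ be the set of $P\in\Gamma\otimes\bQ$ such that $\theta(P)\in V_y$ for some non-zero $\theta\in\End(A)$.

We claim that finitely many of the sets $\Sigma_y$ cover the image of $\Sigma$. We use induction on $\dim Z$, and we can assume that $Z$ is irreducible. Fix $y\in Z(K)$, and let $B'$ be the abelian subvariety generated by $Z-y$. Consider a relation $nP=\phi(z)$ with $P\in\Gamma$ and $z\in Z(K)$.

If $\phi(B')\neq A$, then some non-zero $\theta\in\End(A)$ kills $\phi(B')$. We get $n\theta(P)=\theta\phi(y)$, so $P\in\Sigma_y$. This covers the case $\dim Z=0$.

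Assume that $\phi(B')=A$. Let $\gamma\in A^k(K)$ be a fixed tuple of generators of $\Gamma$, and write $nP=\lambda(\gamma)$ with $\lambda\in\Hom(A^k,A)$. The smallest torsion coset $G\subseteq B\times A^k$ containing $Z\times\{\gamma\}$ is stable under $B'\times\{0\}$, so the homomorphism $(\phi,-\lambda)$ maps $G$ onto $A$. Hence $(z,\gamma)$ lies on a torsion coset of codimension $\dim A>\dim Z$ in $G$. By (ZP), all the points $z$ arising in this way lie in one proper closed subset of $Z$. The inductive hypothesis applies to this subset, and the claim follows.

Each $\Sigma_y$ is an algebraic subset of $\Gamma\otimes\bQ$. Indeed, it is defined by the maximal minors of the linear map $\theta\mapsto\theta(P)\bmod V_y$, which depends linearly on $P$. By Lemma \ref{lem:nondeg} applied to $A^{r+1}$, there are points $P_0,\dots,P_r\in A(K)$ which are independent over $\End(A)$. Let $\Gamma_0$ be the group that they generate, and assume that $\Gamma\supseteq\Gamma_0$. If all the $P_i$ belonged to $\Sigma_y$, then $V_y$ would contain $r+1$ independent vectors $\theta_i(P_i)$, which is impossible. So a non-zero polynomial on $\Gamma\otimes\bQ$ vanishes on $\Sigma$, and $\Sigma$ has density zero.
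\end{proof}

\section{Examples}\label{sec:examples}

The following examples show the limits of our statements.

\begin{EXM}[The number $g$ is optimal]\label{ex:optimal}
Let $L$ have degree $e\geq 1$. Since $J(K)$ is divisible, there is a line bundle $L'$ of degree $g$ with $L'^{\otimes e}\cong L^{\otimes g}$. By the Riemann--Roch theorem, $L'$ has a non-zero section. Its $e$-th power is a section of $L^{\otimes g}$ with at most $g$ distinct zeros.
\end{EXM}

\begin{EXM}[Exceptional line bundles are Zariski dense]\label{ex:dense}
If $[L]$ is torsion, then some power of $L$ has a section which vanishes only at $p_0$. Such $L$ are Zariski dense in $\Pic^e$ for every $e\geq 1$.
\end{EXM}

\begin{EXM}[Infinitely many exceptions over a number field]\label{ex:bielliptic}
Let $C\to E$ be a double cover of an elliptic curve over a number field $F$, with $g\geq 3$ and $E(F)$ infinite. The fibres over $E(F)$ give infinitely many exceptional elements of $\Pic^2(F)$. So Theorem \ref{thm:A}\ref{item:finite} needs an assumption on $J$.
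\end{EXM}

\begin{EXM}[Non-degeneracy is needed in Theorem \ref{thm:B}]
Let $Z$ be a non-zero abelian subvariety of $A=B$, and let $P\in Z(\Qb)$ have infinite order. Take $z_n=nP$ and $\phi_n=1/n$. Then $\phi_n(z_n)=P$ is a non-zero vector, although $\dim Z$ can be smaller than $\dim A$. For $Z=A$ and $P$ as in Lemma \ref{lem:nondeg}, we get equality in Theorem \ref{thm:B}.
\end{EXM}

\begin{EXM}[Theorem \ref{thm:B} fails in positive characteristic]\label{ex:frobenius}
Let $Z$ be a curve of genus at least $2$ over $\mathbb{F}_q$, embedded in its Jacobian $A=B$. Work over the algebraic closure of $\mathbb{F}_q(Z)$, and let $z$ be the generic point of $Z$. It is non-degenerate, since $Z$ generates $A$. Let $\mathrm{Fr}$ be the Frobenius endomorphism of $A$, and put $z_n=\mathrm{Fr}^n(z)\in Z$ and $\phi_n=\mathrm{Fr}^{-n}$. Then $\|\phi_n\|\asymp q^{-n/2}$ tends to zero, while $\phi_n(z_n)=z$ for all $n$.
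\end{EXM}

\end{document}
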